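\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title[The dam-break problem]{On the long time behavior of the dam-break problem for gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the irrotational Euler equations with a free surface over a flat bed. We prove that Ritter's self-similar solution of the Saint-Venant system describes the dam-break flow for as long as this flow exists: the relative energy is $O(t^\gamma)$ for every $\gamma>\frac2{15}$, while Ritter's wave occupies a region of length $3t$. The data may be any finite energy perturbation of the dam-break configuration. For two dimensional flows whose surface is a graph, the estimate depends on no bound for the slope, the height or the velocity. Overturning flows in two and three dimensions are covered when their height and velocity are bounded. The same results hold for centered rarefaction waves on a wet bed. As consequences we obtain Ritter's discharge law and a lower bound for the speed of the front.
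\end{abstract}

\maketitle

\section{Introduction and Main Results}

We study an ideal liquid in irrotational motion above the horizontal bed $\{y=0\}$, with gravity normalized to one. If $\Omega(t)$ is the fluid region, the velocity potential $\phi$ and the pressure $p$ satisfy
\begin{equation}\label{WW}\tag{WW}
\begin{cases}
\Delta\phi=0,\qquad \phi_t+\frac12|\nabla\phi|^2+y+p=0 &\text{in }\Omega(t),\\
\phi_y=0&\text{on the bed},\\
p=0,\qquad D_t:=\partial_t+\nabla\phi\cdot\nabla\ \text{ is tangent} &\text{on the free surface}.
\end{cases}
\end{equation}
We write $u=\phi_x$ and $v=\phi_y$. In the \emph{dam-break problem} the liquid is released from rest in the region $\{x<0,\ 0<y<1\}$. Its classical description is due to Ritter \cite{Ri}. One replaces \eqref{WW} by the Saint-Venant system
\begin{equation}\label{SV}
H_t+(HU)_x=0,\qquad U_t+UU_x+H_x=0,
\end{equation}
whose solution is the following function of $\xi=x/t$:
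\begin{equation}\label{Ritter}
(H,U)=\begin{cases}
(1,0),&\xi\le-1,\\
\left(\frac19(2-\xi)^2,\ \frac23(1+\xi)\right),&-1<\xi<2,\\
(0,2),&\xi\ge2.
\end{cases}
\end{equation}

At the moment of release the flow is not shallow, and \eqref{Ritter} does not describe it. The flow is expected to approach \eqref{Ritter} later on. To our knowledge this has not been proved. The known justifications of \eqref{SV} need smooth data, a depth bounded from below and a bounded interval of shallow water time, and all three conditions fail here (see Subsection \ref{lit}). The aim of this paper is to prove this asymptotic behavior, for large solutions and with a rate.

\medskip

We treat \eqref{Ritter} together with the other expansion waves. By a \emph{rarefaction wave} we mean a pair $(H,U)$ of Lipschitz functions of $\xi=x/t$ that solves \eqref{SV} a.e., and such that
\[
0\le H\le1,\qquad U'=\tfrac23\ \text{ on }I,\qquad (H,U)\text{ is locally constant outside }\bar I,
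\]
where $I$ is a union of at most two bounded open intervals. Up to the choice of a unit of length, this includes every solution of the Riemann problem made of one rarefaction, or of two rarefactions with no dry zone between them. The distance from a flow to $(H,U)$ is measured by the relative energy
\begin{equation}\label{E}
\E(t):=\frac12\int_{\Omega(t)}|\nabla\phi-U\mathbf e_x|^2+\int_{\{y>0\}}\left|\mathbf 1_{\Omega(t)}-\mathbf 1_{\{y<H\}}\right||y-H|,\qquad \E_0:=\liminf_{t\to0^+}\E(t).
\end{equation}
If $\Omega(t)=\{0<y<h(t,x)\}$, the second term is $\frac12\int(h-H)^2\dd x$. A flow that attains the exact dam-break datum in the energy norm has $\E_0=0$.

We begin with two dimensional flows that do not overturn. Throughout, $0<T\le\infty$.

\begin{defn}\label{graph}
A \emph{graph solution} on $(0,T)$ is a solution of \eqref{WW} with $\Omega(t)=\{0<y<h(t,x)\}\subset\R^2$ and the following properties.
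\begin{enumerate}
\item[(i)] $h\geq0$ is continuous. The wet set $\{h>0\}$ is either $(0,T)\times\R$, or $\{x<X(t)\}$ with $X$ locally Lipschitz.
\item[(ii)] $h$ is $C^1$ on the wet set, and $\phi$ is $C^2$ on $\{(t,x,y):h(t,x)>0,\ 0\le y\le h(t,x)\}$.
\item[(iii)] $h$, $\nabla\phi$ and $p$ are bounded on each compact subinterval of $(0,T)$.
\end{enumerate}
\end{defn}

These conditions are only qualitative, and they allow a singularity at $t=0$.

\begin{thm}[Convergence in 2d]\label{T1}
Let $(H,U)$ be a rarefaction wave and $\frac2{15}<\gamma<1$. There is a constant $C$, depending only on $\gamma$ and $(H,U)$, such that every graph solution on $(0,T)$ with $\E_0<\infty$ satisfies
\begin{equation}\label{main}
\E(t)\le C\,(1+\E_0)^{1-\gamma}\,t^\gamma\qquad\text{for }\ 1+\E_0\le t<T.
\end{equation}
In particular, if $T=\infty$, then as $t\to\infty$
\[
\int_\R\Big(|h(t,t\xi)-H(\xi)|^2+\int_0^{h(t,t\xi)}\big((u-U(\xi))^2+v^2\big)(t,t\xi,y)\dd y\Big)\dd\xi=O(t^{\gamma-1}).
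\]
\end{thm}

\begin{rem}
Estimate \eqref{main} holds on the whole interval of existence, with a constant independent of $T$. We do not prove that solutions exist globally, which is not known for these data. We also do not claim that $\frac2{15}$ is optimal.
\end{rem}

\begin{rem}
In the shallow water variables $(t',x')=(\mu t,\mu x)$, with $\E'=\mu\E$, estimate \eqref{main} reads $\E'(t')\le C(\mu+\E_0')^{1-\gamma}(t')^\gamma$ for $t'\ge\mu+\E_0'$. It therefore also justifies the limit $\mu\to0$ for discontinuous data and a dry bed.
\end{rem}

Theorem \ref{T1} yields the two predictions of \eqref{Ritter} that are most used in hydraulics, the first in full and the second as a lower bound.

\begin{cor}[Discharge and front]\label{C1}
Let $(H,U)$ be given by \eqref{Ritter}, let $\frac2{15}<\gamma<1$, and consider a graph solution on $(0,\infty)$ with $\E_0<\infty$. Then
\begin{equation}\label{discharge}
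\int_1^t\int_0^{h(t',0)}u(t',0,y)\dd y\dd t'=\frac8{27}\,t+O\big(t^{\frac{1+\gamma}2}\big).
\end{equation}
If there is a front $X$, it is a convex function of time, and $X(t)\ge2t-O(t^{\frac{4+\gamma}5})$.
\end{cor}

Our second theorem removes the restriction on the shape of the surface. We state it in three dimensions, with a periodic transverse variable $z\in\T=\R/\mathbb Z$. Two dimensional flows are those independent of $z$.

\begin{defn}\label{general}
A \emph{general solution} on $(0,T)$ is a solution of \eqref{WW} in an open set $\Omega\subset(0,T)\times\R_x\times\T_z\times(0,\infty)_y$ with locally Lipschitz boundary, such that the free surface $\Sigma=\partial\Omega\cap\{y>0\}$ is a $C^1$ hypersurface, $\phi\in C^2(\overline\Omega)$, and $y$, $\nabla\phi$, $p$ are bounded in $\Omega$ on each compact subinterval of $(0,T)$. Closures and boundaries are taken in $\{0<t<T\}$. A point of the bed is \emph{wet} if it belongs to $\partial\Omega\setminus\overline\Sigma$.
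\end{defn}

\begin{thm}[Overturning flows in 2d and 3d]\label{T2}
Let $(H,U)$ be a rarefaction wave, $\frac2{15}<\gamma<1$ and $V\ge1$. Consider a general solution on $(0,T)$ with $\E_0<\infty$, and assume that for $t\ge1$:
\begin{enumerate}
\item[(a)] $y+|\nabla\phi|\le V$ in $\Omega(t)$;
\item[(b)] either the whole bed is wet, or there is a $V$-Lipschitz function $X(t)$ such that the bed is wet where $x<X(t)$ and has no wet point where $x>X(t)+V$.
\end{enumerate}
Then \eqref{main} holds, with $C$ depending only on $\gamma$, $V$ and $(H,U)$.
\end{thm}

The proofs go as follows. The relative energy satisfies $\E'=-\int U_xR\dd x$, where $R$ is the excess of momentum flux, or radiation stress \cite{LHS}. For weak solutions of \eqref{SV} one has $R\ge0$, which is why rarefaction waves are stable within that model. For \eqref{WW}, vertical motions lower the pressure. The vertical momentum balance gives, on average and for a two dimensional graph,
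\begin{equation}\label{heur1}
R\ \ge\ \tfrac12(h-H)^2-\int_0^hv^2\dd y .
\end{equation}
The right side can be as negative as $-2$ times the density of $\E$. Since $U_x=\frac2{3t}$, this only leads to $\E\lesssim t^{4/3}$, whereas convergence requires $\E=o(t)$.

The missing information comes from Bernoulli's equation. We use a virial functional that is linear in $\phi$: in a horizontal window, it compares the mean of $\phi$ in the fluid with its mean on the bed. The quadratic terms in its time derivative form a sum of squares, and on average one obtains
\begin{equation}\label{heur2}
R\ \ge\ \tfrac12\int_0^hv^2\dd y-\tfrac12(h-H)^2 .
\end{equation}
The combination $\frac25\eqref{heur1}+\frac35\eqref{heur2}$ bounds $R$ from below by $-\frac15$ times the density of $\E$, and $\frac23\cdot\frac15=\frac2{15}$. Most of the work consists in making ``on average'' precise for large solutions. For graphs, the functional is not controlled by the energy, because the potential may vary strongly across a thin neck. That variation is absorbed by the sum of squares. For overturning flows, part of the liquid may carry a potential unrelated to that of the bed. We show that this part is almost in free fall, so that its mass is small on average.

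\subsection{Previous results}\label{lit}
We refer to Stoker \cite{St} for the classical theory of the dam-break problem. The early stage of the flow was studied in experiments and computations by Stansby, Chegini and Barnes \cite{SCB}, and by matched asymptotic expansions by Korobkin and Yilmaz \cite{KY}. For long time asymptotics and exact solutions within the Saint-Venant model, see \cite{CFOPP,SSIH}. The relative energy method goes back to Dafermos \cite{Da} and DiPerna \cite{Di}. It gives the uniqueness and stability of rarefaction waves in gas dynamics, also in the presence of vacuum \cite{CC,FK}, and Lemma \ref{Lrel} below follows the same computation.

System \eqref{SV} was derived from \eqref{WW} by Kano and Nishida \cite{KN} for analytic data, and by Alvarez-Samaniego and Lannes \cite{AL} and Iguchi \cite{Ig} for Sobolev data; see also \cite{La}. For a surface that meets the bed, de Poyferr\'e \cite{dP} proved a priori estimates, Ming and Wang \cite{MW} proved local well-posedness with surface tension, and Lannes and M\'etivier \cite{LM} treated the shallow water models. These results are local in time.

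\medskip
\noindent{\bf Virial estimates.} Integral identities for \eqref{WW} were studied systematically by Benjamin and Olver \cite{BO}. The closest result to our key estimate is the virial theorem of Alazard and Zuily \cite{AZ}. It is an exact identity, global in space, and it gives equipartition of energy in time average with an error that depends on the maximal slope. Comparing the two computations behind \eqref{heur1} and \eqref{heur2} gives a localized form of their identity. Alazard, Ifrim and Tataru \cite{AIT} proved a Morawetz inequality for solutions that remain small. For KdV and Zakharov--Kuznetsov equations, virial functionals linear in the unknown were used in \cite{MP,MMPP}. We use their technique of localizing such a functional by a time dependent weight and absorbing the errors, through Young's inequality, in the sign-definite quadratic flux.

\subsection*{Organization of this paper}
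Section \ref{S2} collects the balance laws, the sign of the pressure and the relative energy identity. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S3}, and Theorem \ref{T2} in Section \ref{S4}.

\section{Preliminaries}\label{S2}

In this section the solution is either a graph solution or a general solution, with $\E_0<\infty$. Implicit constants may always depend on $(H,U)$.

\subsection{Balance laws}
For a function $g$ defined in the fluid, $[g](t,x)$ denotes its integral over the vertical section of $\Omega(t)$ at abscissa $x$. For a graph, $[g]=\int_0^hg\dd y$. We set
\[
h=[1],\qquad q=[u],\qquad P=[p],\qquad S=[u^2+p].
\]
From \eqref{WW},
\[
D_tu=-p_x,\qquad D_tv=-p_y-1,\qquad D_t\phi=\tfrac12|\nabla\phi|^2-p-y.
\]
If $g$ is $C^1$ up to the boundary, the divergence theorem and the boundary conditions give
\begin{equation}\label{transport}
[g]_t+[ug]_x=[D_tg],\qquad [p_x]=P_x,\qquad [gp_y]=-[g_yp]-(gp)_{\rm bed}.
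\end{equation}
Here $(gp)_{\rm bed}$ is the value at $y=0$, integrated over the wet values of $z$ in three dimensions. For graph solutions \eqref{transport} holds classically on the wet set. For general solutions it holds in distributions. In that case the time slices of $\partial\Omega$ are null sets, so $[g]$ is continuous in $t$ with values in $L^1_{\rm loc}(\R)$.

We obtain the conservation of mass, momentum and energy:
\begin{equation}\label{laws}
h_t+q_x=0,\qquad q_t+S_x=0,\qquad \big[\tfrac12|\nabla\phi|^2+y\big]_t+\big[u\big(\tfrac12|\nabla\phi|^2+y+p\big)\big]_x=0 .
\end{equation}
These laws hold in distributions on all of $(0,T)\times\R$. Indeed, for a graph solution the densities and fluxes are locally $O(h)$, so they are continuous and vanish on the Lipschitz curve $x=X(t)$.

\subsection{The pressure and the front}
The first lemma is the usual maximum principle argument behind Taylor's sign condition, see \cite{Wu}.

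\begin{lem}\label{Lp}
One has $p\ge0$.
\end{lem}

\begin{proof}
Fix $t$. We have $\Delta p=-|\nabla^2\phi|^2\le0$ in $\Omega(t)$, and $p_y=-1$ on the wet bed. Choose $\kappa>0$ with $\kappa y\le\pi/4$ in $\Omega(t)$, and let $\Phi=\cosh(\kappa x)\cos(\kappa y)$. For a graph solution with a front, add to $\Phi$ the term $-\log|(x-X(t),y)|$. Then $\Phi$ is harmonic and bounded below in $\Omega(t)$, and $\Phi_y=0$ on the wet bed. It tends to $+\infty$ as $|x|\to\infty$, and also at the front if the logarithm is present.

For $\epsilon>0$, the superharmonic function $p+\epsilon\Phi$ attains its minimum at a boundary point. This point is not on the wet bed, where $\partial_y(p+\epsilon\Phi)=-1$. So $p=0$ there, and $p+\epsilon\Phi\ge\epsilon\inf\Phi$ in $\Omega(t)$. Let $\epsilon\to0$.
\end{proof}

\begin{lem}\label{Lconvex}
The front $X$ of a graph solution is a convex function.
\end{lem}

\begin{proof}
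We use the convex potential of a divergence-free positive tensor, as in \cite{Se}. Let $W(t,x)=\int_x^\infty(x'-x)h(t,x')\dd x'$. By \eqref{laws}, $W_{xx}=h$, $W_{tx}=-q$ and $W_{tt}=S$. Lemma \ref{Lp} gives $hS\ge h[u^2]\ge q^2$. Hence $W$ is convex, and so is the set $\{W\le0\}=\{x\ge X(t)\}$.
\end{proof}

\subsection{Relative energy}
Define
\begin{gather*}
A=[(u-U)^2+\phi_z^2],\qquad B=[v^2],\qquad \Pi=2[y-H]+H^2,\qquad e=\tfrac12(A+B+\Pi),\\
R=[(u-U)^2]+P-Hh+\tfrac12H^2 .
\end{gather*}
Then $\E=\int e\dd x$. Since $[y]\ge\frac12h^2$, we have $\Pi\ge(h-H)^2$, with equality for graph solutions. By Lemma \ref{Lp},
\begin{equation}\label{crude}
R\ge-h\ge-1-\sqrt{2e}.
\end{equation}

\begin{lem}\label{Lrel}
The function $\E$ is finite on $(0,T)$. For $0<s<\tau<T$,
\begin{equation}\label{rel}
\E(\tau)-\E(s)=-\frac23\int_s^\tau\int_{tI}R\ \frac{\dd x\dd t}t .
\end{equation}
Moreover, $\E(t)\le2\E_0+Ct$ for all $t\in(0,T)$.
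\end{lem}

\begin{proof}
Write $e=[\frac12|\nabla\phi|^2+y]-Uq+(\frac12U^2-H)h+\frac12H^2$, and let
\[
\Gamma=\big[u\big(\tfrac12|\nabla\phi|^2+y+p\big)\big]-US+\big(\tfrac12U^2-H\big)q+\tfrac12UH^2 .
\]
By \eqref{laws} and then \eqref{SV},
\begin{align*}
e_t+\Gamma_x&=-U_xS+(UU_x-U_t-H_x)q+(UU_t-H_t)h+H(H_t+UH_x)+\tfrac12U_xH^2\\
&=-U_x\big(S-2Uq+U^2h-Hh+\tfrac12H^2\big)=-U_xR .
\end{align*}
Also $\Gamma=Ue+\big[(u-U)\big(\frac12|\nabla\phi-U\mathbf e_x|^2+y-H+p\big)\big]$. On a compact time interval, therefore, $e$ and $R$ are bounded and $|\Gamma|\lesssim e+e^{1/2}$, with constants depending on the solution.

Test the identity with $\chi=\exp(-|x|/\ell)$, $\ell\ge1$. The flux term is at most $C\ell^{-1/2}(1+\int e\chi)$. If $\E(s)<\infty$, Gronwall's lemma bounds $\int e\chi$ on $[s,\tau]$ uniformly in $\ell$, and $\ell\to\infty$ gives \eqref{rel}. As $\E_0<\infty$, there are such times $s$ arbitrarily close to $0$. This proves the first two claims.

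By \eqref{rel} and \eqref{crude}, $\E'\lesssim1+(\E/t)^{1/2}$. Thus $M=\sup_{[s,t]}\E$ satisfies $M\le\E(s)+Ct+C(tM)^{1/2}$. Hence $M\le2\E(s)+Ct$, and we let $s\to0$.
\end{proof}

\section{Graph solutions. Proof of Theorem \ref{T1}}\label{S3}

Theorem \ref{T1} rests on the following lower bound for the mean radiation stress.

\begin{lem}\label{Lkey}
For every $\epsilon>0$ there is $C_\epsilon$, depending only on $\epsilon$ and $(H,U)$, such that every graph solution with $\E_0<\infty$ satisfies, for $1\le s<\tau<T$,
\begin{equation}\label{key}
\int_s^\tau\int_{tI}R\ \frac{\dd x\dd t}t\ \ge\ -\Big(\frac15+\epsilon\Big)\int_s^\tau\E(t)\frac{\dd t}t-C_\epsilon\Big(1+\log\frac\tau s\Big).
\end{equation}
\end{lem}

\subsection{End of proof of Theorem \ref{T1}}\label{end}
Assume Lemma \ref{Lkey}. Choose $\epsilon$ with $\gamma=\frac23(\frac15+\epsilon)$, and take $s=1+\E_0$. By Lemma \ref{Lrel}, $\E(s)\le Cs$. With $Y(\tau)=\int_s^\tau\E\dd t/t$, \eqref{rel} and \eqref{key} give
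\[
\tau Y'(\tau)=\E(\tau)\le\gamma Y(\tau)+Cs+C\log(\tau/s).
\]
Multiplying by $\tau^{-\gamma-1}$ and integrating, we find $Y(\tau)\le Cs(\tau/s)^\gamma$. The same inequality then gives $\E(\tau)\le Cs(\tau/s)^\gamma$, which is \eqref{main}. \qed

\medskip
The next three subsections contain the proof of Lemma \ref{Lkey}. From now on $t\ge1$.

\subsection{Setting}
Let $\delta\in(0,\frac12)$ be small, and let
\[
K\ge\delta^{-1},\qquad L=K/\delta .
\]
Constants written $C$, and those implicit in $\lesssim$, do not depend on $\delta$ or $K$. Constants written $C_K$ may depend on both. None of them depends on the solution.

For a function $g(t,x)$, define
\[
\av g(t,x)=\frac1L\int_{x-L/2}^{x+L/2}g(t,x')\dd x',\qquad g_\pm=g(t,x\pm L/2),\qquad e^*=\av e+e_++e_- .
\]
Thus $\av g_x=(g_+-g_-)/L$ and $\int e^*\dd x=3\E$. We only consider points $(t,x)$ whose window $[x-\frac L2,x+\frac L2]$ is wet. We write $\bar U$, $\bar H$ for the values of $U$, $H$ at the center of the window. The oscillations of $U$ and $H$ in the window are $\lesssim L/t$.

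To deal with tall crests we truncate at height $K$. Let $\alpha(y)$ be smooth and nonincreasing, with $\alpha=1$ on $[0,K]$, $\alpha=0$ on $[2K,\infty)$ and $|\alpha'|\le2/K$. Set
\begin{gather*}
n=[\alpha],\quad j=[\alpha u],\quad m=[\alpha v],\quad k=[\alpha uv],\quad \sigma=[\alpha'v],\quad \beta_K=[\mathbf 1_{\{K<y<2K\}}v^2],\\
f=\phi(t,x,0),\qquad \psi=f+m .
\end{gather*}
By Cauchy--Schwarz,
\begin{equation}\label{elem}
n\le2K,\qquad |m|+\sup_{0\le y\le\min(h,2K)}|\phi-f|\lesssim(KB)^{1/2},\qquad [|\alpha'v|]\le2K^{-1/2}\beta_K^{1/2}.
\end{equation}
The virial functional and its flux are
\begin{equation}\label{Xi}
\Xi=\av{[\alpha\phi]}-\av n\av\psi,\qquad \Theta=\av{[\alpha u\phi]}-\av j\av\psi .
\end{equation}
The sign-definite term in their evolution will be
\[
Q=\av{[\alpha u^2]}-2\av j\av{f_x}+\av n\av{f_x^2}=\frac1{L^2}\iint\!\int_0^{h(t,x')}\!\alpha(y)\big(u(t,x',y)-f_x(t,x'')\big)^2\dd y\dd x'\dd x''\ge0,
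\]
where $x'$ and $x''$ range over the window. It controls the velocity on the bed. Indeed, writing $f_x-\bar U=(f_x-u)+(u-U)+(U-\bar U)$ in the triple integral, we get
\begin{equation}\label{Z}
Z:=\av n\av{(f_x-\bar U)^2}\lesssim Q+\av e+C_K/t .
\end{equation}
We also have, at every point of the window,
\begin{equation}\label{osc}
|f-\av f|\le L\av{|f_x|}\le L\big(|\bar U|+\av{(f_x-\bar U)^2}^{1/2}\big).
\end{equation}
Here and below, an average that appears inside another one refers to the same window.

\begin{lem}\label{Lbound}
Let $J^0=\frac35\Xi-\frac25\av{[y\alpha v]}$ and $J^1=\frac35\Theta-\frac25\av{[y\alpha uv]}$. Then
\begin{equation}\label{bound}
|J^0|+|J^1|\le C_K\Big(1+\av e+(1+\av e)^{1/2}Q^{1/2}\Big).
\end{equation}
\end{lem}

\begin{proof}
We have
\[
\Xi=\av{[\alpha(\phi-f)]}-\av n\av m+\av{n(f-\av f)},\qquad \Theta=\av{[\alpha u(\phi-f)]}-\av j\av m+\av{j(f-\av f)}.
\]
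Note that $[\alpha u^2]\lesssim A+K$. By \eqref{elem}, the first two terms of $\Xi$ and of $\Theta$ are at most $C_K(1+\av e)$. The same is true of $\av{[y\alpha v]}$ and $\av{[y\alpha uv]}$. Next, $\av n+\av{|j|}\le C_K\av n^{1/2}(1+\av e)^{1/2}$. By \eqref{osc}, the two remaining terms are at most $C_K(1+\av e)^{1/2}(1+Z^{1/2})$. We conclude with \eqref{Z}.
\end{proof}

\subsection{Dynamics of the virial functional}

\begin{lem}\label{Ldyn}
If $\delta$ is small enough, independently of $K$, then
\begin{equation}\label{local}
\av R+J^0_t+J^1_x\ \ge\ \frac Q4-\frac{\av e}5-C\delta e^*-C\delta^{-3}\av{\beta_K}-\frac{C_K}t(1+e^*).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: identities.} We apply \eqref{transport} to $\alpha$, $\alpha\phi$, $\alpha v$ and $y\alpha v$. In the third case we add Bernoulli's equation on the bed, $f_t+\frac12f_x^2+p|_{y=0}=0$. Since $\alpha'\le0$ and $p\ge0$, we obtain
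\begin{align}
n_t+j_x&=\sigma,\label{i1}\\
[\alpha\phi]_t+[\alpha u\phi]_x&=\tfrac12[\alpha|\nabla\phi|^2]-[\alpha p]-[\alpha y]+[\alpha'v\phi],\label{i2}\\
\psi_t+k_x+\tfrac12f_x^2+n&=[\alpha'(v^2+p)]\le0,\label{i3}\\
[y\alpha v]_t+[y\alpha uv]_x&=[(y\alpha)'(v^2+p)]-[\alpha y]\le[\alpha v^2]+[\alpha p]-[\alpha y].\label{i4}
\end{align}
By \eqref{i1},
\[
\Xi_t+\Theta_x=\av{[\alpha\phi]_t+[\alpha u\phi]_x}-\av\sigma\av\psi-\av n\av\psi_t-\av j\av\psi_x .
\]
Inserting \eqref{i2}, \eqref{i3} and $\av\psi_x=\av{f_x}+\av m_x$, we get
\begin{equation}\label{dXi}
\Xi_t+\Theta_x\ \ge\ \tfrac12Q+\tfrac12\av{[\alpha v^2]}-\av{[\alpha p]}-\av{[\alpha y]}+\av n^2+E_1+E_2,
\end{equation}
where
\[
E_1=\av{[\alpha'v(\phi-f)]}-\av\sigma\av m+\av{\sigma(f-\av f)},\qquad E_2=\av n\av k_x-\av j\av m_x .
\]

\emph{Step 2: the term $E_1$.} By \eqref{elem}, its first two parts are
\[
\lesssim\av B^{1/2}\av{\beta_K}^{1/2}\lesssim\delta\av e+\delta^{-1}\av{\beta_K}.
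\]
For the third part, let $\vartheta=\av{\mathbf 1_{\{h>K\}}}$. On $\{h>K\}$ we have $n\ge K$ and $h-H\ge K/2$. Hence
\[
\vartheta\le\av n/K,\qquad \vartheta\lesssim\av e/K^2 .
\]
Since $\sigma$ vanishes outside this set, $\av{|\sigma|}\le2K^{-1/2}\av{\beta_K}^{1/2}\vartheta^{1/2}$. In \eqref{osc} we combine the term $|\bar U|$ with the second bound for $\vartheta$, and the other term with the first. This gives
\[
|\av{\sigma(f-\av f)}|\lesssim\frac LK\av{\beta_K}^{1/2}\big(\av e^{1/2}+Z^{1/2}\big)\lesssim\delta(\av e+Z)+\delta^{-3}\av{\beta_K}.
\]
Therefore, by \eqref{Z},
\begin{equation}\label{E1}
|E_1|\lesssim\delta(\av e+Q)+\delta^{-3}\av{\beta_K}+C_K/t .
\end{equation}

\emph{Step 3: the term $E_2$.} Write $j=Un+\tilde j$ and $k=Um+\tilde k$. Then $|\tilde j|\le(2KA)^{1/2}$, $|\tilde k|\le e$, and
\[
E_2=\av n\av{\tilde k}_x-\av{\tilde j}\av m_x+\frac1L\Big(\av{(U_+-U)n}\,m_+-\av{(U_--U)n}\,m_-\Big),
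\]
where $U_\pm$ are the values of $U$ at the ends of the window. By \eqref{elem}, the first two terms are $\lesssim(K/L)e^*$ and the last one is $\lesssim(K/t)(|m_+|+|m_-|)$. Thus
\begin{equation}\label{E2}
|E_2|\lesssim\delta e^*+C_K(1+e^*)/t .
\end{equation}

\emph{Step 4: conclusion.} Let
\[
R_K=[\alpha p]-Hn+\tfrac12H^2,\qquad \Pi_K=2[\alpha(y-H)]+H^2 .
\]
Since $\alpha\le1$, with equality for $y\le H$, we have $\Pi_K\le\Pi$. Also $0\le h-n\le(h-K)_+\le2\Pi/K$. Together with $p\ge0$, this gives
\begin{equation}\label{RK}
R\ge R_K-4\delta e .
\end{equation}
We substitute $[\alpha y]=\frac12\Pi_K+Hn-\frac12H^2$ in \eqref{i4} and \eqref{dXi}. In the latter we use
\[
\av n^2-2\av{Hn}+\av{H^2}\ge(\av n-\bar H)^2-C_K/t\ge-C_K/t .
\]
The resulting inequalities are
\begin{align}
\av{R_K}-\av{[y\alpha v]}_t-\av{[y\alpha uv]}_x&\ge\tfrac12\av{\Pi_K}-\av{[\alpha v^2]},\label{first}\\
\av{R_K}+\Xi_t+\Theta_x&\ge\tfrac12Q+\tfrac12\av{[\alpha v^2]}-\tfrac12\av{\Pi_K}+E_1+E_2-C_K/t .\label{second}
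\end{align}
In $\frac25\eqref{first}+\frac35\eqref{second}$, the main terms on the right add up to
\[
\tfrac3{10}Q-\tfrac1{10}\av{[\alpha v^2]+\Pi_K}\ \ge\ \tfrac3{10}Q-\tfrac15\av e .
\]
Now \eqref{local} follows from \eqref{E1}, \eqref{E2} and \eqref{RK}, once $\delta$ is so small that the multiple of $\delta Q$ in \eqref{E1} is at most $Q/20$.
\end{proof}

\subsection{Integration over the fan. Proof of Lemma \ref{Lkey}}\label{integration}
Fix $1\le s<\tau<T$, and abbreviate
\[
Y=\int_s^\tau\E\frac{\dd t}t,\qquad Y_K=\int_s^\tau\int_\R\beta_K\frac{\dd x\dd t}t,\qquad \lambda=1+\log\frac\tau s .
\]
Let
\[
\mathcal D=\{(t,x):\ s<t<\tau,\ x\in tI,\ h(t,x)>0\},
\]
and let $d(t,x)$ be the distance from $(t,x)$ to $\R^2\setminus\mathcal D$. For a number $\Lambda\ge L$ to be chosen, put $\mathcal N=\mathcal D\cap\{d<3\Lambda\}$. We claim that
\begin{equation}\label{layer}
\iint_{\mathcal N}\frac{\dd x\dd t}t\le C_\Lambda\lambda .
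\end{equation}
Indeed, $\partial\mathcal D$ lies in the union of the lines $t=s$ and $t=\tau$, at most four rays, and the graph of $X$. By Lemma \ref{Lconvex}, this graph consists of at most two monotone arcs. Inside a square of side $\ell\ge1$, a line or a monotone arc meets $O(\ell)$ cells of the unit grid. Hence $\mathcal N\cap\{\ell\le t<2\ell\}$ has area at most $C_\Lambda\ell$. Summing over $\ell=2^is<\tau$ proves \eqref{layer}.

Our weight is
\begin{equation}\label{weight}
\omega=\frac{\zeta^2}t,\qquad \zeta=\min\Big\{1,\frac{(d-\Lambda)_+}\Lambda\Big\}.
\end{equation}
It is Lipschitz and compactly supported. Windows centered in its support lie in $\mathcal D$, so \eqref{local} holds there. On that support $t\ge\Lambda$, and so $\kappa:=|\nabla_{t,x}\zeta|+1/t$ satisfies $\kappa\le2/\Lambda$. Since $\nabla_{t,x}\zeta$ vanishes a.e. outside $\mathcal N$, \eqref{layer} gives
\begin{equation}\label{kappa}
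\iint_{\operatorname{supp}\zeta}\kappa\,(1+e^*)\frac{\dd x\dd t}t\le\frac6\Lambda Y+C_\Lambda\lambda .
\end{equation}
We have $|\nabla_{t,x}\omega|\le2\zeta\kappa/t$. By Lemma \ref{Lbound} and Young's inequality,
\[
|J^0\omega_t+J^1\omega_x|\le\tfrac14\omega Q+C_K\kappa(1+e^*)/t .
\]
Multiply \eqref{local} by $\omega$ and integrate by parts. The terms containing $Q$ cancel, and \eqref{kappa} yields
\begin{equation}\label{integrated}
\iint\av\omega R=\iint\omega\av R\ \ge\ -\Big(\frac15+C\delta+\frac{C_K}\Lambda\Big)Y-C\delta^{-3}Y_K-C_{K,\Lambda}\lambda .
\end{equation}
We now fix $\Lambda=\Lambda(\delta,K)\ge L$ so that $C_K/\Lambda\le\delta$.

Next we remove the weight. One has $0\le\av\omega\le\mathbf 1_{\mathcal D}/t$, with equality on the right in $\mathcal D\setminus\mathcal N$. On $\mathcal N$ we use \eqref{crude} in the form $R\ge-\delta e-C/\delta$, together with \eqref{layer}. At dry points $R=\frac12H^2\ge0$. Hence
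\begin{equation}\label{almost}
\int_s^\tau\int_{tI}R\ \frac{\dd x\dd t}t\ \ge\ -\Big(\frac15+C\delta\Big)Y-C\delta^{-3}Y_K-C_K\lambda .
\end{equation}

Finally, we average over the height of the truncation. Let $N=\lceil\delta^{-4}\rceil$ and $K_i=2^i/\delta$ for $1\le i\le N$. The layers $\{K_i<y<2K_i\}$ are disjoint, so $\sum_i\beta_{K_i}\le B\le2e$. Therefore
\[
\frac{\delta^{-3}}N\sum_{i=1}^NY_{K_i}\le2\delta Y .
\]
The mean of the $N$ inequalities \eqref{almost} is \eqref{key} with $C\delta$ in place of $\epsilon$. Since $\delta$ can be taken arbitrarily small, Lemma \ref{Lkey} is proved, and with it Theorem \ref{T1}. \qed

\subsection{Discharge and front. Proof of Corollary \ref{C1}}
Here the constants may depend on $\E_0$. By Theorem \ref{T1} and Lemma \ref{Lrel}, $\E(t)\lesssim t^\gamma$ for $t\ge1$.

Let $\eta=h-H$ and $g=q-HU=U\eta+[u-U]$. Then $\eta_t+g_x=0$ and
\[
|g|\lesssim|\eta|+(hA)^{1/2}\lesssim e^{1/2}+e^{3/4}.
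\]
Fix $t\geq1$ and test this equation with $1+x/t$ on $-t<x<0$. We obtain
\[
\int_1^tg(t',0)\dd t'=-\int_{-t}^0\big(\eta(t,x)-\eta(1,x)\big)\Big(1+\frac xt\Big)\dd x+\frac1t\int_1^t\int_{-t}^0g\dd x\dd t' .
\]
By H\"older's inequality the right side is $\lesssim t^{\frac{1+\gamma}2}+t^{\frac{1+3\gamma}4}\lesssim t^{\frac{1+\gamma}2}$. Since $HU=\frac8{27}$ at $\xi=0$, this proves \eqref{discharge}.

The convexity of $X$ is Lemma \ref{Lconvex}. If $X(t)<2t$, let $\ell=\min\{2t-X(t),3t\}$. Then $h=0$ on $(2t-\ell,2t)$, and
\[
2\E(t)\ge\int_{2t-\ell}^{2t}H^2\dd x=\frac{\ell^5}{405\,t^4}.
\]
So $\ell\lesssim t^{(4+\gamma)/5}$, and in particular $\ell=2t-X(t)$ for large $t$. \qed

\section{Overturning flows and the 3D case. Proof of Theorem \ref{T2}}\label{S4}

By Subsection \ref{end}, it suffices to prove \eqref{key} under the hypotheses of Theorem \ref{T2}. In this section $t\ge1$, and all constants may depend on $V$. Note that $h\le V$, so no truncation in height is needed. We truncate the values of the potential instead.

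\subsection{Setting}
Fix an even function $0\le\rho\in C_c^\infty(-1,1)$ of integral one, and let $L\ge1$. We now denote by $\av g$ the convolution in $x$ of $g$ with $\rho_L=L^{-1}\rho(\cdot/L)$. The window of $(t,x)$ is $[x-L,x+L]$, and $g^\dagger$ is the mean of $|g|$ over it. Then
\[
|\av g|+L|\av g_x|\lesssim g^\dagger,\qquad \int e^\dagger\dd x=\E .
\]
Put $m=[v]$ and $k=[uv]$. By \eqref{transport},
\begin{equation}\label{vertical}
m_t+k_x=p_{\rm bed}-h,\qquad [yv]_t+[yuv]_x=B+P-[y].
\end{equation}

Consider the points whose window lies over the wet bed. Define
\[
f=\int_\T\phi(t,x,z,0)\dd z,\qquad b=\int_\T|\nabla\phi|^2(t,x,z,0)\dd z\ge f_x^2,\qquad \Psi=\av{f+m}.
\]
Bernoulli's equation on the bed and \eqref{vertical} give
\begin{equation}\label{Psi}
\Psi_t=-\av k_x-\tfrac12\av b-\av h,\qquad \Psi_x=\av{f_x}+\av m_x .
\end{equation}
In particular $\Psi$ is $C^1$, and $|\Psi_t|+|\Psi_x|\lesssim1$. At the fluid points above the window of $(t,x)$, let
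\[
\theta=\phi-\Psi,\qquad w=\tfrac12|\nabla\phi|^2-y-\Psi_t-u\Psi_x,
\]
where $\Psi$ and its derivatives are evaluated at the center $(t,x)$. Then $|w|\lesssim1$. For $C^1$ functions $F$ and $g$,
\begin{equation}\label{renorm}
\av{[gF(\theta)]}_t+\av{[ugF(\theta)]}_x=\av{[F(\theta)D_tg+gF'(\theta)(w-p)]}.
\end{equation}
To see this, apply \eqref{transport} to $gF(\phi-c)$ with $c$ constant and convolve with $\rho_L$. Then set $c=\Psi(t,x)$ and use the chain rule.

By (a), on the part of the bed under the window we have $|\theta|\le M:=V(2L+1)+V^2$. Choose a $C^1$ function $G$ with
\[
0\le G\le1,\qquad G=0\text{ on }[-M,M],\qquad G=1\text{ outside }[-2M,2M],\qquad |G'|\lesssim M^{-1}G^{1/2}.
\]
The square of a standard cutoff will do. Let $F(\theta)=\int_0^\theta(1-G)$, so that $|F|\le2M$. The quantity
\[
r=\av{[G(\theta)]}
\]
measures the mass whose potential is far from the potential of the bed.

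\subsection{Dynamics}

\begin{lem}\label{Ldyn2}
Consider either the set of points whose window lies over the wet bed, or the set of points whose window lies in $\{x>X(t)+V\}$. On each of them there are $C^1$ functions $J^0$, $J^1$ with $|J^0|+|J^1|\lesssim L$ and
\begin{equation}\label{local2}
\av R+J^0_t+J^1_x\ \ge\ -\frac{\av e}5-\frac CLe^\dagger-\frac{CL}t .
\end{equation}
\end{lem}

\begin{proof}
On the second set $p_{\rm bed}=0$. By \eqref{crude} and \eqref{vertical}, $\av R\ge-\av h=\av m_t+\av k_x$. So we take $J^0=-\av m$ and $J^1=-\av k$. We now work on the first set.

\emph{Step 1: the mass $r$.} Apply \eqref{renorm} with $g=v$ and with $G$ in place of $F$. Since $G(\theta)$ vanishes on the bed and $\theta_y=v$, \eqref{transport} gives
\[
[G(\theta)D_tv]=[vG'(\theta)p]-[G(\theta)].
\]
The pressure terms cancel, and we are left with
\begin{equation}\label{fall}
\av{[vG(\theta)]}_t+\av{[uvG(\theta)]}_x=-r+\av{[vG'(\theta)w]}\le-\frac r2+\frac C{M^2}\av e .
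\end{equation}
In the last step we used $|\av{[vG'(\theta)w]}|\lesssim M^{-1}r^{1/2}\av B^{1/2}$.

\emph{Step 2: the pressure.} Apply \eqref{renorm} with $g=1$. Since $p\ge0$ and $|w|\lesssim1$,
\[
\av{[F(\theta)]}_t+\av{[uF(\theta)]}_x=\av{[(1-G(\theta))(w-p)]}\ge\av{[w]}-\av P-C_1r
\]
for some constant $C_1$. Set
\[
\Xi=\av{[F(\theta)-2C_1vG(\theta)]},\qquad \Theta=\av{[uF(\theta)-2C_1uvG(\theta)]}.
\]
Then $|\Xi|+|\Theta|\lesssim L$, and \eqref{fall} eliminates $r$:
\begin{equation}\label{P}
\av P+\Xi_t+\Theta_x\ge\av{[w]}-CM^{-2}\av e .
\end{equation}

By Cauchy--Schwarz, $\av{[u^2]}+\av h\av b\ge2\av q\av{f_x}$. Hence \eqref{Psi} gives
\[
\av{[w]}\ge\tfrac12\av B-\av{[y]}+\av h^2+E,\qquad E=\av h\av k_x-\av q\av m_x .
\]
Write $q=Uh+\tilde q$ and $k=Um+\tilde k$, so that $|\tilde q|+|m|\lesssim e^{1/2}$ and $|\tilde k|\le e$. Then
\[
E=\av h\av{\tilde k}_x-\av{\tilde q}\av m_x+\int\rho_L'(x-x')\big(\av hU(t,x')-\av{Uh}\big)m(t,x')\dd x' .
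\]
The first two terms are $\lesssim e^\dagger/L$. The third is $\lesssim1/t$, since the oscillation of $U$ in the window is $\lesssim L/t$ and $m$ is bounded.

\emph{Step 3: conclusion.} We use
\[
R\ge P-Hh+\tfrac12H^2,\qquad [y]=\tfrac12\Pi+Hh-\tfrac12H^2,\qquad \av h^2-2\av{Hh}+\av{H^2}\ge-CL/t .
\]
With these, the second identity in \eqref{vertical} and inequality \eqref{P} give
\begin{align*}
\av R-\av{[yv]}_t-\av{[yuv]}_x&\ge\tfrac12\av\Pi-\av B,\\
\av R+\Xi_t+\Theta_x&\ge\tfrac12\av B-\tfrac12\av\Pi-Ce^\dagger/L-CL/t .
\end{align*}
Add $\frac25$ of the first line to $\frac35$ of the second, and use $B+\Pi\le2e$. This is \eqref{local2}, with $J^0=\frac35\Xi-\frac25\av{[yv]}$ and $J^1=\frac35\Theta-\frac25\av{[yuv]}$.
\end{proof}

\subsection{End of proof of Theorem \ref{T2}}
Fix $1\le s<\tau<T$, and let $Y$ and $\lambda$ be as in Subsection \ref{integration}. Define
\[
\mathcal F=\{s<t<\tau,\ x\in tI\},\qquad \mathcal D=\mathcal F\setminus\{X(t)\le x\le X(t)+V\},
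\]
with $\mathcal D=\mathcal F$ if the whole bed is wet. Let $d$ be the distance to $\R^2\setminus\mathcal D$, and let $\omega$ be the weight \eqref{weight} with $\Lambda=2L$. Lemma \ref{Ldyn2} applies near each point of its support.

Let $\mathcal N=\mathcal F\cap\{d<3\Lambda\}$. A point of $\mathcal N$ lies within $3\Lambda$ of the line $t=s$, of the line $t=\tau$ or of an edge of the fan, or else it satisfies $|x-X(t)|\le C_L$, because $X$ is $V$-Lipschitz. Therefore
\[
\iint_{\mathcal N}\frac{\dd x\dd t}t+\iint\Big(|\nabla_{t,x}\omega|+\frac\omega t\Big)\dd x\dd t\le C_L\lambda .
\]
Multiplying \eqref{local2} by $\omega$ and integrating by parts, we obtain
\[
\iint\av\omega R\ge-\Big(\frac15+\frac CL\Big)Y-C_L\lambda .
\]
Moreover $0\le\av\omega\le\mathbf 1_{\mathcal F}/t$, with equality on the right in $\mathcal F\setminus\mathcal N$, and $R\ge-V$ by \eqref{crude}. Consequently
\[
\int_s^\tau\int_{tI}R\ \frac{\dd x\dd t}t\ge-\Big(\frac15+\frac CL\Big)Y-C_L\lambda .
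\]
For $L$ large this is \eqref{key}, and Theorem \ref{T2} follows as in Subsection \ref{end}. \qed

\end{document}
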